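\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eu}{\mathrm{e}}
\newcommand{\OB}{\mathrm{OB}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Com}{\mathcal{C}}

\begin{document}

\title[Maximal contact $3$-manifolds]
{Maximal contact $3$-manifolds \\ and the geography of their Stein fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that there are contact $3$-manifolds to which every closed contact $3$-manifold is Stein cobordant. Any compact Stein surface thus embeds in a Stein filling of one fixed contact manifold. Our examples include all the graph manifolds $Y_{g,h,n}$ for which Baykur and Van Horn-Morris found arbitrarily large Stein fillings, as well as all fibered hyperbolic $3$-manifolds. We also determine exactly which Boothby--Wang circle bundles have this property. Outside two strips of bounded width, the Stein fillings of any such manifold realize all admissible pairs of Euler characteristic and signature with $-\frac{7}{11}\eu\leq\sigma\leq\frac13\eu$.
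\end{abstract}

\maketitle

\section{Introduction}

How much can the Stein fillings of one contact $3$-manifold differ from each other? Stipsicz \cite{St} proved that $2\eu+3\sigma$ is bounded below on them, where $\eu$ is the Euler characteristic and $\sigma$ the signature, and conjectured that both numbers take only finitely many values. Baykur and Van Horn-Morris \cite{BV1} disproved this. For $g\geq2$, $h\geq1$ and $n\leq 2h-2$ they put a contact structure $\xi_{g,h,n}$ on a graph manifold $Y_{g,h,n}$, and gave it Stein fillings with $\eu\to\infty$ and, for $g=2$, with $\sigma\to-\infty$. Further examples came from arbitrarily long positive factorizations of mapping classes \cite{BV2,DKP,BMV}, and Stenhede \cite{Ste} recently showed that some of these have support genus one. In contrast, the fillings have bounded topology when the contact manifold is planar \cite{Pl,Ka}, although there can be infinitely many of them \cite{Ba}, and when it has a Calabi--Yau or a uniruled cap \cite{LMY}.

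We will prove that the fillings of these graph manifolds are not just large: together they contain every compact Stein surface. Write $Z\prec Y$ if there is a Stein cobordism with concave end $Z$ and convex end $Y$. Call a closed connected contact $3$-manifold $Y$ \emph{maximal} if $Z\prec Y$ for every closed connected contact $3$-manifold $Z$. Overtwisted manifolds have the opposite property \cite{EH}. Any finite collection of contact manifolds has an upper bound \cite{La,CoE}, and maximal elements exist if one allows strong symplectic cobordisms \cite{La}. For Stein and for exact cobordisms their existence was left open in \cite{BCS,La,CoE} and \cite[Question 7.46]{MZ}. Our main theorem settles this in dimension three.

\begin{theorem}\label{main}
The following contact $3$-manifolds are maximal.
\begin{enumerate}
\item The manifolds $(Y_{g,h,n},\xi_{g,h,n})$, for all $g\geq2$, $h\geq1$ and $n\leq2h-2$.
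\item The Boothby--Wang circle bundle $P_{g,s}$ of Euler number $-s$ over a surface of genus $g$, for all $1\leq s\leq 2g-3$.
\item Every closed hyperbolic surface bundle over the circle, with a tight contact structure whose Euler class is extremal on the fiber.
\item The manifold supported by the open book whose page is a torus with two boundary components $d_1,d_2$ and whose monodromy is $t_{d_1}^3t_{d_2}^2$.
\end{enumerate}
In particular, if $Y$ is any one of these, every compact Stein surface is, up to deformation, a sublevel set in a Stein filling of $Y$.
\end{theorem}

The range in (2) is sharp, since for $s\geq 2g-2$ the Stein fillings of $P_{g,s}$ have bounded Betti numbers \cite{LMY}. So is the genus in (4), by the results on planar manifolds quoted above. Arbitrarily large fillings of $P_{g,s}$ were found in \cite{BMV} for $s\leq2g-4$. It is also shown there that for $s=2g-3$ the boundary multitwist has no arbitrarily long factorizations into nonseparating positive twists, so this case was out of reach of that method.

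Maximality lets us prescribe the characteristic numbers of the fillings. The residue of $\eu+\sigma$ modulo $4$ is the same for all Stein fillings of a given contact manifold. In a large region this is the only constraint.

\begin{theorem}\label{geography}
Let $Y$ be a maximal contact $3$-manifold. There is a constant $C$ such that every pair of integers $(\eu,\sigma)$ with the correct residue of $\eu+\sigma$ modulo $4$ and with
\[ -\tfrac{7}{11}\,\eu+C\;\leq\;\sigma\;\leq\;\tfrac13\,\eu-C \]
is the Euler characteristic and signature of a Stein filling of $Y$.
\end{theorem}

For comparison, the fillings whose signatures are computed in \cite{BV1} have $\sigma/\eu\to-\frac35$. We know of no earlier example of a contact $3$-manifold whose Stein fillings have arbitrarily large positive signature. We do not prove that the two slopes are optimal. However, Proposition~\ref{sharp} shows that a better upper slope would contradict the conjectural symplectic Bogomolov--Miyaoka--Yau inequality, and that a better lower slope would contradict the superconformal simple type conjecture of Mari\~no, Moore and Peradze.

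The article is organized as follows. Section~\ref{Prelim} collects the results we quote, chiefly the classification of extremal tight contact structures by Honda, Kazez and Mati\'c \cite{HKM}. In Section~\ref{Bundles} we use it to change the monodromy of a surface bundle at will by Legendrian surgeries. Since one hyperbolic manifold can fiber with fibers of arbitrarily large genus, its fibers have room for the page of any open book, and this gives the first maximal manifolds. In Section~\ref{Examples} we find one such surface bundle with an open book of genus one, and locate its monodromy inside the relations that describe our other examples. Theorem~\ref{geography} is proved in Section~\ref{Geo}.

\section{Preliminaries}\label{Prelim}

Manifolds are compact and oriented, and contact structures are positive and cooriented. We often omit the contact structure from the notation.

\subsection{Stein cobordisms}

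We have $Z\prec Y$ exactly when $Y$ is the convex end of a cobordism built from $[0,1]\times Z$ by attaching Weinstein handles of index at most two \cite{CE}. The relation is transitive. Hence if $Y$ is maximal and $Y\prec Y'$, then $Y'$ is maximal. Attaching a $2$-handle performs Legendrian surgery, whose framing is one less than the contact framing. Stein fillable manifolds are tight, and Legendrian surgery preserves tightness \cite{Wa}.

A \emph{ribbon} in a contact $3$-manifold is an embedded surface $R$ with boundary on which some contact form restricts to a Liouville form $\beta$. It has a standard neighborhood $[-\epsilon,\epsilon]\times R$ with contact form $dz+\beta$. Examples are a slightly shrunk page of an open book, a slightly shrunk positive region of a convex surface, and a thin annulus tangent to the contact planes along a Legendrian knot.

\begin{theorem}[Avdek \cite{Av}]\label{Avdek}
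Let $R_1,R_2$ be disjoint copies of a ribbon $(R,\beta)$ in a closed, possibly disconnected, contact $3$-manifold $Y$. Remove their standard neighborhoods, with edges rounded, and glue the resulting boundaries by $(z,x)\mapsto(-z,x)$. This gives a contact manifold $Y^{\#}$ with $Y\prec Y^{\#}$. The cobordism has one $(k+1)$-handle for each $k$-handle of $R$.
\end{theorem}

We call $Y^{\#}$ the \emph{sum along} $R_1$ and $R_2$.

\subsection{Mapping class groups and open books}

Let $\Sigma_g^s$ be the surface of genus $g$ with $s$ boundary components, $\Gamma_g^s$ its mapping class group, and $t_c$ the right-handed Dehn twist along $c$. For mapping classes $u,v$ we write $u\geq v$ if $uv^{-1}$ is a product, possibly empty, of right-handed twists along nonseparating curves. This relation is transitive, and $u\geq v$ implies $pu\,q\geq pv\,q$ for all $p,q$. So deleting nonseparating twists from a positive word makes it smaller. Inequalities persist when we enlarge the surface or cap boundary components with disks. In the group $\Gamma_g$ of a closed surface, every element is a product of right-handed nonseparating twists.

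For a chain of curves $c_1,\dots,c_{2k+1}$ we write $t_i=t_{c_i}$. The chain relation says that $(t_1\cdots t_{2k+1})^{2k+2}$ is the product of the two boundary twists of a neighborhood of the chain.

Let $\OB(F,\phi)$ be the contact manifold supported by the open book with page $F$ and monodromy $\phi$. Every closed contact $3$-manifold has this form with $F=\Sigma_k^1$ for some $k\geq1$. Adding a $1$-handle to the page attaches a Weinstein $1$-handle. Composing the monodromy with $t_c^{\pm1}$, for $c$ homologically nontrivial, is contact $\mp1$-surgery on a Legendrian copy of $c$ on a page; see \cite{Et}. Therefore:

\begin{lemma}\label{pages}
Let $F\subset F'$ be connected surfaces such that every component of $F'\setminus F$ meets $\partial F'$. If $v$ is supported in $F$ and $u\geq v$ on $F'$, then $\OB(F,v)\prec\OB(F',u)$.
\end{lemma}

\subsection{Convex surfaces}

We refer to \cite{Ho1,Ho2} for the following facts. The dividing set cuts a closed convex surface $G$ into regions $R_+$ and $R_-$, and $\langle c_1(\xi),[G]\rangle=\chi(R_+)-\chi(R_-)$. If $\xi$ is tight and $G$ has positive genus, no dividing curve is contractible.

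Let $c\subset G$ be a curve disjoint from the dividing set. If each component of $G\setminus c$ contains a dividing curve, then after a small isotopy $c$ is Legendrian, with contact framing equal to the surface framing. Along such a curve one can \emph{fold} $G$, which creates two new dividing curves parallel to it. So if $c$ cuts off a side of positive genus that has no dividing curves, we can still realize $c$ in the same way, by first folding along a nonseparating curve in that side.

The attaching arc $\alpha$ of a bypass consists of one segment in $R_-$ and one in $R_+$. Start $\alpha$ with the first of these, so that it crosses a strip of $R_-$. Attaching the bypass cuts this strip along $\alpha$. One of the two loose ends is joined to $R_-$ at the final point of $\alpha$, by a band following $\alpha$. The other end stays free, and we call the side of $\alpha$ containing it the \emph{free side}. If an attachment along an arc would not change the isotopy class of the dividing set for the trivial reason that it moves a half-disk, then that bypass exists in any invariant neighborhood of $G$. Attachments along disjoint arcs can be done in either order.

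\subsection{Extremal contact structures on surface bundles}

Let $G$ be a closed surface of genus at least two. An \emph{extremal bundle} is a $G$-bundle $M$ over the circle with a tight contact structure $\xi$ such that $\langle c_1(\xi),[G]\rangle=\chi(G)$. If the evaluation is $-\chi(G)$, we reverse the orientations of both the fiber and the base. On any convex fiber of an extremal bundle we have $\chi(R_-)=0$, so $R_-$ is a nonempty union of essential annuli.

A \emph{slice} is a tight contact structure on $G\times[0,1]$ with convex boundary such that, for $i=0,1$, the negative region of $G\times\{i\}$ is one annulus with nonseparating core $\gamma_i$, and $\gamma_0$ is not isotopic to $\gamma_1$. Slices in a bundle are understood to be bounded by fibers.

\begin{theorem}[Honda--Kazez--Mati\'c \cite{HKM}]\label{HKM}
\leavevmode
\begin{enumerate}
\item[(a)] The relative Euler class of a slice, which is additive under stacking, is dual to one of $\pm[\gamma_0]\pm[\gamma_1]$. If these four classes are distinct, it determines the slice up to isotopy relative to the boundary.
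\item[(b)] \textup{(Freedom of choice.)} For every nonseparating curve $\gamma$, a slice contains a convex surface parallel to its boundary whose negative region is one annulus with core $\gamma$.
\item[(c)] If $\psi$ is pseudo-Anosov, its mapping torus $M_\psi$ carries exactly one contact structure $\xi_\psi$, up to isotopy, which makes it an extremal bundle.
\end{enumerate}
\end{theorem}

\section{Stein cobordisms between surface bundles}\label{Bundles}

Call a mapping class \emph{irreducible} if it preserves no essential multicurve up to isotopy. Pseudo-Anosov classes are irreducible. So are periodic classes whose mapping torus is Seifert fibered over the sphere with three exceptional fibers, as an invariant multicurve would give an essential torus. The goal of this section is the following theorem, which contains Theorem~\ref{main}(3).

\begin{theorem}\label{bundles}
Every extremal bundle with irreducible monodromy is maximal.
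\end{theorem}

\subsection{Finding a slice}

The next lemma is proved in \cite{HKM} for pseudo-Anosov monodromy. We also need it for periodic monodromy, so we include a proof along similar lines.

\begin{lemma}\label{slice}
An extremal bundle with irreducible monodromy contains a slice.
\end{lemma}

\begin{proof}
It suffices to find a convex fiber on which $R_-$ is a single nonseparating annulus. Cutting along it then gives a slice, since the monodromy moves the core of the annulus.

Let $r$ be the least number of annuli in $R_-$ over all convex fibers, and cut $M$ along a fiber $G$ with $r$ annuli. The dividing sets at the two ends of $G\times[0,1]$ are not isotopic. Choose a nonseparating curve $c$ that meets them minimally in different numbers of points, at least four at each end. The Imbalance Principle \cite{Ho1}, applied to a convex annulus $c\times[0,1]$, gives a bypass on one side of $G$ along a subarc of $c$. Both segments of this arc are essential in their regions.

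\emph{Claim.} Suppose a convex fiber with $r$ annuli has a bypass along an arc $\alpha$ whose segments are essential arcs in an annulus $A\subset R_-$ and in a component $Q$ of $R_+$. Then $\partial Q\subset\partial A$, and there is such a bypass whose segment in $Q$ does not separate $Q$.

Let $\alpha'$ be an arc disjoint from $\alpha$ that crosses $A$ next to $\alpha$ on the free side, and then runs in $Q$ to a point of $\partial Q$ not lying between the two crossings. Once the bypass along $\alpha$ is attached, $\alpha'$ cuts a half-disk off the free end of $A$. An attachment along $\alpha'$ would only move this half-disk to the final point of $\alpha'$. So there is a bypass along $\alpha'$, and because the arcs are disjoint, we can attach it to the original fiber instead.

If $\alpha$ separates $Q$, the part on its free side is not a disk. We can then choose $\alpha'$ not to separate $Q$, and replace $\alpha$ by $\alpha'$. Now $Q\setminus\alpha$ is connected, so a new $\alpha'$ can be led to any boundary circle of $Q$. If that circle belonged to another annulus, the bypass along $\alpha'$ would cut $A$ open and make it a finger of that annulus, leaving $r-1$ annuli. This proves the claim.

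If $A$ is nonseparating, the claim gives $\partial Q=\partial A$. Then $G=Q\cup A$ and we are done. If $A$ is separating, attach the bypass provided by the claim. It replaces $A$ by an annulus $A'$ whose core is made of a nonseparating arc of $Q$ and an arc of $A$, so $A'$ is nonseparating. The new fiber has $r$ annuli, and it has a bypass on the opposite side that undoes the attachment. The arc of that bypass crosses $A'$, and both of its segments are essential because it turns $A'$ back into $A$. Applying the claim to it finishes the proof.
\end{proof}

\subsection{Changing the monodromy}

The following is a direct consequence of the freedom of choice in \cite{HKM}.

\begin{lemma}\label{realize}
Let $c_1,\dots,c_N$ be homotopically nontrivial simple closed curves on $G$. Any slice contains disjoint surfaces $G_1,\dots,G_N$, parallel to its boundary and appearing in this order, such that $c_i$ is Legendrian on $G_i$ and its contact framing is the surface framing.
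\end{lemma}

\begin{proof}
Choose nonseparating curves $\gamma'_i$ disjoint from $c_i$. By Theorem~\ref{HKM}(b) we may shrink the slice so that the curve at its top is isotopic to none of the $\gamma_i'$. Use Theorem~\ref{HKM}(b) to find $G_1$ with curve $\gamma_1'$. The region above $G_1$ is again a slice, so we find $G_2$ in it, and so on. Finally realize $c_i$ on $G_i$, after folding if $c_i$ is separating.
\end{proof}

Suppose the slice lies in an extremal bundle with monodromy $\phi$. The Weinstein handles attached along these curves have framing $-1$ relative to the fiber, so they are Lefschetz handles. The surgered manifold is a bundle with monodromy $t_{c_N}\cdots t_{c_1}\phi$. It is tight, and it is extremal because some fiber is untouched. The product of twists can be any element of $\Gamma_g$, so Theorem~\ref{HKM}(c) gives:

\begin{corollary}\label{up}
If an extremal bundle $M$ with fiber of genus $g$ contains a slice, then $M\prec(M_\psi,\xi_\psi)$ for every pseudo-Anosov $\psi\in\Gamma_g$.
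\end{corollary}

\begin{proposition}\label{equivalent}
Let $M,M'$ be extremal bundles with irreducible monodromies and fibers of the same genus. Then $M\prec M'$, and both are Stein fillable.
\end{proposition}

\begin{proof}
Fix a pseudo-Anosov $\psi\in\Gamma_g$. By Lemma~\ref{slice} and Corollary~\ref{up} we have $M\prec M_\psi$. We show that $M_\psi\prec M'$.

Inside a slice of $M'$ choose three consecutive slices $N_0,N_1,N_2$, bounded by four fibers whose curves $\gamma_0,\dots,\gamma_3$ are linearly independent in homology. Choose positive words $w,w'$ such that surgery along $w$ changes the monodromy of $M'$ to $\psi$, and $w'w=1$ in $\Gamma_g$. Realize the curves of both words in $N_1$. Surgery along the curves of $w$ gives $(M_\psi,\xi_\psi)$. Further surgery along those of $w'$ gives back the smooth manifold $M'$, with $N_1$ replaced by a slice $N_1'$ that has the same boundary.

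Both $N_0\cup N_1\cup N_2$ and $N_0\cup N_1'\cup N_2$ are slices, so their relative Euler classes involve only $\gamma_0$ and $\gamma_3$. Thus the classes of $N_1$ and of $N_1'$ both cancel the $\gamma_1$ term of $N_0$ and the $\gamma_2$ term of $N_2$, and so they are equal. By Theorem~\ref{HKM}(a), $N_1'$ is isotopic to $N_1$ relative to the boundary. Hence the final contact manifold is $M'$.

It remains to give one Stein fillable example in each genus. Stabilize the Legendrian $(2,2g+1)$ torus knot with $tb=2g-1$ and rotation number $0$ a total of $2g-2$ times, all with the same sign. Legendrian surgery on the result is $0$-surgery, which is a bundle with fiber of genus $g$ and is Seifert fibered over $S^2(2,2g+1,4g+2)$. The Euler class evaluates on the fiber as the rotation number $\pm(2g-2)$.
\end{proof}

\subsection{Changing the fiber}

\begin{proof}[Proof of Theorem~\ref{bundles}]
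By Proposition~\ref{equivalent}, it is enough to treat one bundle of each genus $g\geq2$. Choose a pseudo-Anosov $\psi\in\Gamma_g$ that acts trivially on homology \cite{Th2}, and let $(M,\xi)=(M_\psi,\xi_\psi)$. This manifold is hyperbolic and Stein fillable, and $b_1(M)>1$.

The fiber class lies in an open cone in $H_2(M;\mathbb{R})$ on which the Thurston norm $x$ is linear, and whose primitive integral classes are all fibers \cite{Th1}. These fibers have arbitrarily large genus, and their monodromies are pseudo-Anosov. Since $\xi$ is tight, the linear function $x+c_1(\xi)$ is nonnegative on the cone \cite{El}. It vanishes on the original fiber, which is an interior point, so it vanishes identically. Thus $(M,\xi)$ is an extremal bundle for every one of these fibrations.

Now let $Z=\OB(\Sigma_k^1,\phi)$ be any closed contact $3$-manifold. Write $\phi$ as a word in nonseparating twists and their inverses, and let $\phi_+$ be the word obtained by deleting the inverses. Then $\phi_+\geq\phi$. Choose one of the above fibrations of $M$ with fiber genus $g'>k$, and a slice $N$ for it. Take a convex fiber $G$ disjoint from $N$ and parallel to one of its ends. The positive region of $G$ gives a ribbon $R\cong\Sigma_{g'-1}^2$. Embedding $\Sigma_k^1$ in $R$, we get from Lemma~\ref{pages} that
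\[ Z\prec Z_+:=\OB(R,\phi_+). \]

Let $M'$ be the sum of $Z_+\sqcup M$ along a page of $Z_+$ and the ribbon $R\subset M$. Glue a Stein filling of $M$ to the cobordism of Theorem~\ref{Avdek}. This shows that $Z_+\prec M'$. Since $\phi_+$ is a positive word, $Z_+$ is Stein fillable, and so $M'$ is Stein fillable and tight.

The complement of the neighborhood of a page in $Z_+$ is a product $[0,1]\times R$. Hence $M'$ is obtained smoothly by cutting $M$ along $R\subset G$ and regluing by $\phi_+$, so it is again a bundle with fiber of genus $g'$. It still contains the slice $N$, and in particular it is extremal. Corollary~\ref{up}, applied with the monodromy of the genus $g'$ fibration of $M$, gives $M'\prec M$. Altogether $Z\prec Z_+\prec M'\prec M$.
\end{proof}

\section{Families of maximal contact $3$-manifolds}\label{Examples}

\subsection{An open book of genus one}

Let $S\cong\Sigma_1^2$ be a neighborhood of a chain $c_1,c_2,c_3$, with boundary curves $d_1,d_2$. Set
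\[ \psi_0=t_1^{10}\,t_2\,t_1^2\,t_3\,t_2\,t_{d_1}. \]

\begin{proposition}\label{seed}
$\OB(S,\psi_0)$ is an extremal bundle with fiber of genus two and irreducible monodromy. In particular, it is maximal.
\end{proposition}

\begin{proof}
The word $\psi_0$ defines an allowable Lefschetz fibration $W$ over the disk, which is a Stein filling of $\OB(S,\psi_0)$. We first identify $W$ smoothly.

The page $S$ is obtained from a neighborhood $S_0\cong\Sigma_1^1$ of $c_1\cup c_2$ by adding a $1$-handle, over which $d_1$ and $c_3$ each run once. Slide the handle of $c_3$ over that of $d_1$, and cancel the latter with this $1$-handle. We get the handlebody of the fibration with fiber $S_0$ and word $t_1^{10}t_2t_1^3t_2$, except that the framing of the last $c_1$-handle is lowered by one.

Starting from the end of the word, slide each handle over the preceding handle with the same letter. Then cancel the two remaining $1$-handles with the first $c_1$-handle and the first $c_2$-handle. This is the usual passage from a positive $3$-braid to its plumbing diagram. It leaves a chain of unknots $u_1,\dots,u_{12}$, where $u_i$ is the difference of the $(i+1)$st and $i$th $c_1$-handles, and an unknot $v$ coming from the two $c_2$-handles. The unknot $v$ clasps only $u_{10}$, the one whose letters interleave with its own. No handle was slid over the last $c_1$-handle, so $u_{12}$ has framing $-3$ and all other framings are $-2$.

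So $W$ is a star-shaped plumbing of spheres with center $u_{10}$. Its legs have continued fractions $[2]=2$, $[2,3]=\frac53$ and $[2,\dots,2]=\frac{10}{9}$. The boundary is Seifert fibered over $S^2(2,5,10)$ with Euler number $-2+\frac12+\frac35+\frac9{10}=0$. It is therefore a bundle over the circle with irreducible monodromy of order $10$. The fiber $G$ has
\[ \chi(G)=10\left(-1+\tfrac12+\tfrac15+\tfrac1{10}\right)=-2. \]

Since $W$ is simply connected, $H_2(\partial W)=\mathbb{Z}[G]$ maps isomorphically onto the kernel of the intersection form of $W$. Thus
\[ \pm[G]=\sum_{i=1}^{10} i\,u_i+6u_{11}+2u_{12}+5v. \]
An essential sphere $u$ in a Stein surface satisfies $u^2+|c_1(W)\cdot u|\leq-2$ \cite{LM}, and $c_1(W)$ is characteristic. So $c_1(W)$ vanishes on the $(-2)$-spheres and is $\pm1$ on $u_{12}$. Hence it is $\pm2$ on $G$, and Theorem~\ref{bundles} applies.
\end{proof}

We now record some classes that are larger than $\psi_0$. Put
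\[ D=t_{d_1}t_{d_2}=(t_1t_2t_3)^4=(t_3t_2t_1)^4,\qquad U=t_1t_2t_1^2t_2t_3t_1. \]

\begin{lemma}\label{words}
On $S$ the following hold.
\begin{enumerate}
\item[(a)] $D\geq U$ and $(t_3t_2t_1)^2(t_1t_2t_3)^2\geq U$.
\item[(b)] $t_{d_1}DU$ is at least a conjugate of $\psi_0$.
\item[(c)] $t_{d_1}^3t_{d_2}^2\geq\psi_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), keep the letters in positions $1,2,4,7,8,9,10$ of $(t_1t_2t_3)^4$, and those in positions $3,5,6,7,8,9,10$ of the second word.

For (b), let $w=t_2t_1t_3t_2$. Then $D=(t_1wt_1)^2$ and $w\geq t_2t_1t_2=t_1t_2t_1\geq t_1^2$, so $D\geq t_1^8$. As $D$ is central, we may insert it anywhere in $U$. This gives $DU\geq t_1t_2t_1^{10}t_2t_3t_1$, which is conjugate to $t_1^{10}t_2t_1^2t_3t_2$.

Part (c) follows from (a) and (b), since $t_{d_1}^3t_{d_2}^2=t_{d_1}D^2$ is central.
\end{proof}

Part (c), Lemma~\ref{pages} and Proposition~\ref{seed} prove Theorem~\ref{main}(4).

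\subsection{Circle bundles}

The manifold $P_{g,s}$ is $\OB(\Sigma_g^s,\Delta)$, where $\Delta$ is the product of the boundary twists. The braid and lantern substitutions below are modeled on those of \cite{BMV,BHM}.

\begin{proof}[Proof of Theorem~\ref{main}(2)]
View $\Sigma_g^2$ as a neighborhood of a chain $c_1,\dots,c_{2g+1}$, with boundary curves $\delta_1,\delta_2$. Let $S$ be a neighborhood of $c_1\cup c_2\cup c_3$, and let $x_1,x_2$ bound a neighborhood of $c_5\cup\dots\cup c_{2g+1}$. Label these so that $d_i,x_i,\delta_i$ bound a pair of pants for $i=1,2$.

Let $m=2g-2$. Split the full twist on $2g+2$ strands into the full twists on the first $4$ and on the last $m$ strands, and the crossings between the two groups. Lifted to $\Sigma_g^2$, this reads
\[ t_{\delta_1}t_{\delta_2}=D\,t_{x_1}t_{x_2}\,X_m\overline{X}_m, \qquad
X_m=\prod_{j=1}^m t_{j+3}t_{j+2}t_{j+1}t_j, \]
where $\overline{X}_m$ is $X_m$ read backwards. The braid relations give $X_{j-1}t_{i+j-1}=t_iX_{j-1}$ for $i=1,2,3$, so
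\[ X_j\geq X_{j-1}\,t_{j+2}t_{j+1}t_j=t_3t_2t_1\,X_{j-1}. \]
Hence $X_m\geq(t_3t_2t_1)^m$, and likewise $\overline{X}_m\geq(t_1t_2t_3)^m$. The product of these two powers is $D^{g-1}$ for odd $g$, and $D^{g-2}(t_3t_2t_1)^2(t_1t_2t_3)^2$ for even $g$. By Lemma~\ref{words}(a), in both cases
\begin{equation}\label{start}
\Delta\geq t_{d_1}^{g-1}\,t_{d_2}^{g-1}\,t_{x_1}t_{x_2}\,U \qquad\text{on }\Sigma_g^2.
\end{equation}

Next we trade a twist $t_{d_1}$ for a new boundary component. Glue a pair of pants to $\delta_1$, and call the new boundary curves $\delta',\delta''$. In the four-holed sphere bounded by $d_1,x_1,\delta',\delta''$ we have a lantern relation
\[ t_{\delta'}t_{\delta''}=t_{\delta_1}\,t_yt_z\,t_{d_1}^{-1}t_{x_1}^{-1}, \]
where $y,z$ are nonseparating and $d_1,y,\delta'$ bound a pair of pants. All the twists on the right side of \eqref{start} commute with $t_y$ and $t_z$. So on the new surface \eqref{start} holds with one $t_{d_1}$ fewer, and with $y,\delta'$ in the roles of $x_1,\delta_1$. Do this $g-2$ times on each of the two sides. Keeping the names $x_1,\delta_1$, we obtain
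\[ \Delta\geq D\,t_{x_1}U\qquad\text{on }\Sigma_g^{2g-2}. \]

Cap $\delta_1$ with a disk. This makes $x_1$ isotopic to $d_1$, so $\Delta\geq t_{d_1}DU$ on $\Sigma_g^{2g-3}$. Since $\Delta$ is central, Lemma~\ref{words}(b) gives $\Delta\geq\psi_0$. Capping further components gives the same inequality on $\Sigma_g^s$ for $1\leq s\leq2g-3$. The complement of $S$ is connected, so Lemma~\ref{pages} and Proposition~\ref{seed} finish the proof.
\end{proof}

\begin{remark}
The disk bundle of Euler number $s$ over $\Sigma_g$ is a symplectic cap for $P_{g,s}$. Its first Chern class is $2-2g+s$ on the zero section. For $s\geq2g-2$ it is thus a Calabi--Yau or a uniruled cap, and the Stein fillings have bounded Betti numbers by \cite{LMY}. So each $P_{g,s}$ either is maximal or has fillings of bounded topology.
\end{remark}

\subsection{Graph manifolds}

We recall the definition of $(Y_{g,h,n},\xi_{g,h,n})$ from \cite{BV1}. Let $\delta$ be the boundary of $\Sigma_g^1$, and let $\Com_h\subset\Gamma_g^1$ be the set of products of $h$ commutators. A relation
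\begin{equation}\label{LF}
t_\delta^{-n}=B\,\Phi,\qquad B\in\Com_h,\quad \Phi\geq1,
\end{equation}
defines a genus $g$ Lefschetz fibration over $\Sigma_h$ with a section of square $n$. Removing a regular fiber and the section leaves a Stein filling of $(Y_{g,h,n},\xi_{g,h,n})$, and this contact boundary does not depend on the relation. In \cite[Section~3]{BV1} the filling is built from the fibration over a disk containing all critical values, by one Stein cobordism for each $1$-handle of the base. Thus
\begin{equation}\label{tap}
\OB(\Sigma_g^1,\Phi)\prec Y_{g,h,n}.
\end{equation}
We need a relation \eqref{LF} with $\Phi\geq\psi_0$. The one below is a variant of the relations of Baykur, Korkmaz and Monden \cite{BKM} that are used in \cite{BV1}.

\begin{proof}[Proof of Theorem~\ref{main}(1)]
Write $\Sigma_g^1$ as the union of a four-holed sphere bounded by $\delta,a,b,c$ and a copy of $\Sigma_{g-2}^3$ bounded by $a,b,c$. Take a lantern relation
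\[ t_\delta t_at_bt_c=t_xt_yt_z, \]
where $x,y,z$ enclose $\delta$ together with $a,b,c$ respectively. The curves $x,a$ bound a subsurface $S_x\cong\Sigma_{g-1}^2$ in which $b$ and $c$ are nonseparating. Similarly $y,b$ bound a subsurface containing $a$ and $c$. Set
\[ T_x=t_xt_at_b^{-1}t_c^{-1},\qquad T_y=t_yt_bt_a^{-1}t_c^{-1}. \]

The chain relation in $S_x$ is $t_xt_a=(t_1\cdots t_{2g-1})^{2g}$. Let $S$ be a neighborhood of the first three curves of this chain. Its complement in $\Sigma_g^1$ is connected. Deleting letters gives $t_xt_a\geq D$ and $t_xt_a\geq t_1^4$. By conjugation, $t_xt_a\geq t_b^4$ and $t_xt_a\geq t_c^4$. Therefore $T_x^4\geq(t_xt_a)^2$, and by Lemma~\ref{words}(c)
\begin{equation}\label{large}
T_x^8\geq(t_xt_a)^4\geq D^3t_c\geq\psi_0\,t_c.
\end{equation}
In the same way $T_y^8\geq1$.

Let $\K$ be the set of classes $t_pt_q^{-1}$, where $p,q$ are disjoint curves whose union does not separate. This is a single conjugacy class, closed under inversion. So $K^jK'^j$ is a commutator for all $K,K'\in\K$ and all $j$.

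We claim that $t_\delta^{2-2h}\geq B\psi_0$ for some $B\in\Com_h$. For $h=1$ take $B=T_x^{-8}=(t_bt_x^{-1})^8(t_ct_a^{-1})^8$ and use \eqref{large}.

For $h\geq2$ put $K_0=t_zt_a^{-1}\in\K$. The lantern relation gives
\[ K_0\,t_\delta^{-1}=(t_ct_y^{-1})(t_bt_x^{-1}). \]
As $t_\delta$ is central, it follows that $t_\delta^{-1}\K\subset\K\K\subset\Com_1$, and then that $t_\delta^{-2}\K\subset\Com_1\K$. By induction, $t_\delta^{3-2h}K_0^{-1}\in\Com_{h-1}$. On the other hand, let $B_1$ be the commutator $(t_ct_y^{-1})^9(t_ct_x^{-1})^9$. Since $t_a,t_b,t_c$ commute with each other and with $t_x,t_y$, comparing exponents and using \eqref{large} gives
\[ K_0\,t_\delta^{-1}=t_b\,T_y^8\,B_1\,T_x^8\,t_c^{-1}\geq B_1\psi_0. \]
Multiplying by $t_\delta^{3-2h}K_0^{-1}$ on the left proves the claim.

Finally $t_\delta\geq1$, so $t_\delta^{-n}\geq B\psi_0$ for every $n\leq2h-2$. Then \eqref{LF} holds with $\Phi=B^{-1}t_\delta^{-n}\geq\psi_0\geq1$. By Lemma~\ref{pages} and \eqref{tap}, $\OB(S,\psi_0)\prec Y_{g,h,n}$.
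\end{proof}

For the last sentence of Theorem~\ref{main}, stack a Stein cobordism from $\partial W$ to $Y$ on the given Stein surface $W$.

\section{The geography of Stein fillings}\label{Geo}

Every contact $3$-manifold has a symplectic cap \cite{EH}, and $\eu+\sigma$ is divisible by $4$ on a closed almost complex $4$-manifold. Gluing on a fixed cap shows that $\eu+\sigma$ is constant modulo $4$ on the Stein fillings of a fixed contact manifold.

\subsection{Main construction}

Call a vector $(e_1,\sigma_1)$ a \emph{step} if some contact $3$-manifold has Stein fillings $W_n$, $n\geq1$, with
\[ (\eu(W_n),\sigma(W_n))=(e_0,\sigma_0)+n\,(e_1,\sigma_1) \]
for some $e_0,\sigma_0$. We will produce three steps, and then use maximality to bring them all to the same boundary.

\begin{proposition}\label{torus}
Let $X\to T^2$ be a relatively minimal Lefschetz fibration with closed fibers of genus at least two. Then $(\eu(X),\sigma(X))$ is a step.
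\end{proposition}

\begin{proof}
Cut $X$ along the preimage of an essential simple loop of regular values. We get a Lefschetz fibration $V$ over an annulus, which is a cobordism from a mapping torus $M_\phi$ to itself. Fix a pseudo-Anosov $\psi$. Choose relatively minimal Lefschetz fibrations over the annulus $V'$ and $V''$, going from $M_\psi$ to $M_\phi$ and from $M_\phi$ to $M_\psi$. Let $V_n$ be the union of $V'$, then $n$ copies of $V$, then $V''$.

This is again a Lefschetz fibration over an annulus. It is built from $[0,1]\times M_\psi$ by attaching Lefschetz handles along homotopically nontrivial curves on successive fibers. By Lemmas~\ref{slice} and~\ref{realize}, these can be taken to be Weinstein handles attached to $(M_\psi,\xi_\psi)$. The convex end is extremal, so it is $(M_\psi,\xi_\psi)$ by Theorem~\ref{HKM}(c). Stack $V_n$ on a fixed Stein filling, which exists by Proposition~\ref{equivalent}. By Novikov additivity, each copy of $V$ contributes $(\eu(X),\sigma(X))$.
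\end{proof}

The Cartwright--Steger surface has $\eu=3$ and $\sigma=1$. Its Albanese map is a stable fibration of genus $19$ over an elliptic curve \cite{CKY,KY}, hence a relatively minimal Lefschetz fibration. So $(3,1)$ is a step. The genus two fibration over $T^2$ with ten nonseparating vanishing cycles in \cite{BV1} has signature $-6$, so $(10,-6)$ is a step.

For the third step we cancel positive twists against negative ones, as in \cite{BKM,DKP}. Here one of the two curves is separating and the other is not, so no diffeomorphism of the page can exchange them. We use Theorem~\ref{Avdek} instead.

\begin{proposition}\label{low}
$(11,-7)$ is a step.
\end{proposition}

\begin{proof}
Let $F=\Sigma_1^1$, with boundary $\delta$ and curves $a,b$ meeting once. The class $t_a^{-1}t_\delta=t_b(t_at_b)^5$ is a product of eleven nonseparating twists. Its $n$th power defines a Stein filling $W_n$ of $Z_n=\OB(F,t_\delta^nt_a^{-n})$ with $\eu(W_n)=11n-1$. This filling is the complement of a section and a fiber of type $I_n$ in the elliptic surface $E(n)$. The removed neighborhood has signature $1-n$ and $\sigma(E(n))=-8n$, so $\sigma(W_n)=-7n-1$.

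Write $Z_0=\OB(F,\mathrm{id})=H_1\cup H_2$, where each $H_i$ is a product $F\times[0,1]$ with convex boundary whose dividing set is the binding. After folding along $a$, we can realize a level copy of $\delta$ in $H_1$ as a Legendrian knot $L_1$ whose contact framing is the page framing. Contact $(-1/n)$-surgery on $L_1$ is Legendrian surgery on $n$ push-offs, so the result is tight. It turns $H_1$ into a product reglued by $t_\delta^n$, with the same convex boundary. Such a product carries a unique tight contact structure, and the result is $\OB(F,t_\delta^n)$ by \cite{To}. Let $L_2$ be a Legendrian copy of $a$ on a page in $H_2$. Then $Z_n$ is obtained from $Z_0$ by contact $(-1/n)$-surgery on $L_1$ and contact $(+1/n)$-surgery on $L_2$.

Take annular ribbons $R_1,R_2$ along push-offs of $L_1,L_2$, placed so that $L_1$ lies just above the standard neighborhood of $R_1$, and $L_2$ just below that of $R_2$. Let $Z^{\#}$ be the sum of $Z_0$ along $R_1$ and $R_2$. The gluing identifies the top of the first neighborhood with the bottom of the second. So in $Z^{\#}$ the knots $L_1$ and $L_2$ are Legendrian push-offs of each other, and the two surgeries cancel \cite{DG}. The sum and the surgeries take place in disjoint regions. Therefore the sum of $Z_n$ along the same ribbons is also $Z^{\#}$, for every $n$.

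By Theorem~\ref{Avdek}, adding one $1$-handle and one $2$-handle to $W_n$ gives a Stein filling of $Z^{\#}$. It has $\eu=11n-1$ and $\sigma=-7n-1+\epsilon_n$, where $|\epsilon_n|\leq1$. Since $\eu+\sigma$ is constant modulo $4$, the number $\epsilon_n$ does not depend on $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{geography}]
Take one filling from each of the three families, and form their boundary connected sum. The boundary $Z$ is independent of the choices. Stack on it a fixed Stein cobordism from $Z$ to $Y$. We obtain Stein fillings of $Y$ with
\[ (\eu,\sigma)=(e_0,\sigma_0)+i\,(3,1)+j\,(11,-7)+k\,(10,-6) \]
for all $i,j,k\geq0$, where $e_0,\sigma_0$ are constants. Put $e'=\eu-e_0$ and $\sigma'=\sigma-\sigma_0$, and use the coordinates
\[ p=\tfrac14(e'+\sigma'),\qquad q=2e'+3\sigma'. \]
Pairs with the correct residue correspond to integer points $(p,q)$, and the three steps become $(1,9)$, $(1,1)$ and $(1,2)$.

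Suppose $p\leq q\leq 9p-56$. Write $q-p=8i+k$ with $0\leq k\leq7$, and set $j=p-i-k$. Then $0\leq i\leq p-7$, so $j\geq0$, and $(p,q)$ is realized. Finally, $4(q-p)=7e'+11\sigma'$ and $4(9p-q)=e'-3\sigma'$. So the inequalities of the theorem imply $p\leq q\leq9p-56$ when $C$ is large.
\end{proof}

\subsection{The two boundary slopes}

Consider the following two conjectures on closed symplectic $4$-manifolds $X$ with $b_2^+>1$. We write $\chi_h=\frac14(\eu+\sigma)$ and $c_1^2=2\eu+3\sigma$.
\begin{itemize}
\item[(BMY)] $\sigma(X)\leq\frac13\eu(X)$.
\item[(SST)] If $b_1(X)=0$ and $\chi_h-c_1^2>3$, then the Seiberg--Witten series
\[ h\mapsto\sum_\kappa\pm SW(\kappa)\,e^{\langle\kappa,h\rangle},\qquad h\in H_2(X;\mathbb{R}), \]
with signs determined by a characteristic class, vanishes at $h=0$ to order at least $\chi_h-c_1^2-2$.
\end{itemize}
The second is the symplectic case of the superconformal simple type conjecture \cite{MMP}. Feehan and Leness \cite{FL} derive it from their $SO(3)$ monopole cobordism formula, which rests on a gluing hypothesis.

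\begin{proposition}\label{sharp}
Let $Y$ be any closed contact $3$-manifold. There is a constant $C$ such that every Stein filling of $Y$ satisfies $\sigma\leq\frac13\eu+C$ if \textup{(BMY)} holds, and $\sigma\geq-\frac7{11}\eu-C$ if \textup{(SST)} holds.
\end{proposition}

\begin{proof}
Fix a simply connected cap $(N,\omega)$ for $Y$ with $b_2^+(N)>1$ \cite{EMM}. For a Stein filling $W$ let $X=W\cup N$. The first claim follows by additivity.

For the second, note that $X$ is simply connected, since $\pi_1(Y)$ surjects onto $\pi_1(W)$. The form $\omega$ and its primitive on $Y$ define a class in $H^2(N,Y;\mathbb{R})$. After perturbing $\omega$ in the interior and rescaling, we may assume this class is integral. As $W$ is exact, the symplectic class $[\omega_X]$ is its extension by zero. So $d=K_X\cdot[\omega_X]$ is an integer independent of $W$.

By Taubes \cite{Ta}, $SW(K_X)=\pm1$, and every basic class $\kappa\neq\pm K_X$ has $|\kappa\cdot[\omega_X]|<d$. On the line $h=t\,PD[\omega_X]$, the series is thus a nonzero Laurent polynomial in $e^t$ with exponents in $[-d,d]$. It vanishes at $t=0$ to order at most $2d$. By (SST), $\chi_h-c_1^2\leq2d+3$ on $X$. Since $4(c_1^2-\chi_h)=7\eu+11\sigma$, the claim follows by additivity.
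\end{proof}

Under these two conjectures, Theorem~\ref{geography} therefore determines the characteristic numbers of the Stein fillings of a maximal manifold up to two strips of bounded width. Without them, the lower bound available to us is that of Stipsicz, which has slope $-\frac23$.

\subsection{Final remarks}

We close with one more family of examples and a question.

\smallskip
\noindent\textbf{Homology spheres.} The link of $x^2+y^5+z^r=0$, with its canonical contact structure, is $\OB(\Sigma_2^1,(t_1t_2t_3t_4)^r)$. Since $(t_1t_2t_3t_4)^{10}=t_\delta$, Theorem~\ref{main}(2) and Lemma~\ref{pages} show that it is maximal for every $r\geq10$. In particular, the Brieskorn homology sphere $\Sigma(2,5,11)$ is maximal.

\smallskip
\noindent\textbf{A possible dichotomy.} Among Boothby--Wang circle bundles, having arbitrarily large Stein fillings is equivalent to being maximal. We do not know whether this holds for all closed contact $3$-manifolds.

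\end{document}
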